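\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{An absolute bound for sharply multiply transitive sets of permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jordan showed that a sharply $k$-transitive group of finite degree $n\geq k+3$ has $k\leq5$.
We prove that $k$ remains bounded when the group is replaced by an arbitrary set of permutations.
Every sharply $k$-transitive set of degree $n\geq k+3$ has $k\leq10$, and if $k\geq7$ then $n\leq68$.
The proof counts common tangents of ovals in a derived projective plane.
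As a consequence, no permutation code of length $n$ and minimum distance $d$ with $4\leq d\leq n-10$ attains the bound $n!/(d-1)!$.
\end{abstract}

\section{Introduction}
A set of permutations of $n$ letters is sharply $k$-transitive if any ordered $k$-tuple of distinct letters is sent to any such tuple by exactly one of its members.
The symmetric group is an example for $k=n,n-1$, and the alternating group for $k=n-2$.
Jordan \cite{J} proved that the only groups with this property and $4\leq k\leq n-3$ are the Mathieu groups $M_{11}$ and $M_{12}$.

The existence problem for sets is a long-standing one.
It asks when the basic upper bound for permutation codes of Frankl--Deza \cite{FD} and Blake--Cohen--Deza \cite{BCD} is attained; see \cite{Qu} for a survey.
Bonisoli--Quattrocchi \cite{BQ} extended Jordan's theorem to sets which contain the identity and are closed under inversion, and M\"uller--Nagy \cite{MN} excluded sharply transitive subsets of certain groups.
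If ``exactly one'' is relaxed to ``a constant number'', then sets of size $n^{O(k)}$ exist for all $k$ and $n$ by Kuperberg--Lovett--Peled \cite{KLP}.

For arbitrary sets with $4\leq k\leq n-3$, the classification of Minkowski planes of even order by Heise \cite{H} and Percsy \cite{P} leads to the conclusion that $n-k$ is odd.
In the odd case, the obstructions known to us come from the Bruck--Ryser theorem \cite{BR}, from divisibility conditions, and from the classification of small structures.
For every fixed $k$ they leave infinitely many degrees open, and to our knowledge it was not known whether $k$ is bounded.
We prove that $k\leq10$, and that at most $25$ pairs $(n,k)$ with $k\geq7$ can occur, all with $n\leq68$.
We do not decide these $25$ pairs, and our method does not bound $n$ for $k=4,5,6$.

In Section~\ref{sec:ovals}, we attach to a sharply $k$-transitive set a projective plane of order $n-k+2$ carrying $k-2$ families of ovals.
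In Section~\ref{sec:main}, we count common tangents of ovals from different families.
A parity argument gives one common tangent for most pairs of ovals which meet, and an exact count shows that there is little room for further ones.
On the other hand, many families of ovals have to overlap, and this produces further common tangents.
The comparison gives our main inequality.

Sections~\ref{sec:even} and \ref{sec:steiner} contain short proofs of the parity and divisibility conditions on $n-k$.
In Section~\ref{sec:bound}, we deduce the bounds on $k$ and $n$.
The only results used without proof are the nonexistence of the Steiner systems $S(4,5,15)$ and $S(4,5,17)$.
Without them we still obtain $k\leq13$, and $n\leq68$ for $k\geq7$.

\section{Ovals obtained from sharply $k$-transitive sets}\label{sec:ovals}
Let $\Omega$ be a set of size $n$.
We call $(i,j)\in\Omega\times\Omega$ the cell in row $i$ and column $j$, and we identify a permutation $x$ of $\Omega$ with the set of cells $\{(i,x(i))\mid i\in\Omega\}$.
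A set of cells is independent if no two of them share a row or a column.
A cell is compatible with a set of cells if it shares no row or column with any of them.

\begin{definition}
A set $S$ of permutations of $\Omega$ is a sharply $k$-transitive set of degree $n$ if every independent set of $k$ cells is contained in exactly one member of $S$.
Two members of $S$ touch if they have exactly $k-2$ cells in common.
\end{definition}

From now on, $S$ is a sharply $k$-transitive set of degree $n$ with $4\leq k\leq n-3$, and
$$q=n-k+2.$$
Distinct members of $S$ share at most $k-1$ cells, and an independent set of $k-1$ cells lies in exactly $q-1$ members.
The first two lemmas are the standard tangency and derivation properties of Minkowski planes, written in our notation.

\begin{lemma}\label{touch}
Let $y\in S$, let $B\subset y$ have $k-2$ cells, and let $Z\notin y$ be a cell compatible with $B$.
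Then exactly one member $x$ containing $B\cup\{Z\}$ touches $y$, and it satisfies $x\cap y=B$.
\end{lemma}
\begin{proof}
Exactly $q-2$ cells of $y$ are compatible with $B\cup\{Z\}$.
Each lies in exactly one of the $q-1$ members containing $B\cup\{Z\}$, and none of these members contains two of them.
So exactly one member contains none.
\end{proof}

Let $B$ be an independent set of $k-2$ cells.
The cells compatible with $B$ form a $q\times q$ array, and we call them finite points.
Each member of $S$ containing $B$ has $q$ finite points, and we call it an ordinary line.
Two finite points in different rows and columns lie on exactly one ordinary line.
Hence the rows, the columns and the ordinary lines form an affine plane of order $q$.
There are $q(q-1)$ ordinary lines, and two distinct ones are parallel if and only if they touch.
We denote the projective completion by $\pi_B$, and the points at infinity of the rows and of the columns by $I$ and $J$, respectively.

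For $P\in B$, we define
$$\cO_P=\{x\in S\mid x\cap B=B\setminus\{P\}\}.$$
Outside $B$, a member $x\in\cO_P$ consists of one cell in the row of $P$, one cell in the column of $P$, and $q-1$ finite points.
Let $v(x)$ be the column of the first of these cells, and let $h(x)$ be the row of the second.
They are the unique column and row of the array which contain no finite point of $x$.

An oval is a set of $q+1$ points with no three collinear, and a tangent is a line meeting it in exactly one point.
Each point of an oval lies on exactly one tangent.

\begin{lemma}\label{oval}
For $x\in\cO_P$, the finite points of $x$ together with $I$ and $J$ form an oval of $\pi_B$.
Its tangents are $h(x)$, $v(x)$ and the ordinary lines touching $x$.
\end{lemma}
\begin{proof}
An ordinary line shares $k-3$ cells of $B$ with $x$.
So it contains at most two finite points of $x$, and exactly one if and only if it touches $x$.
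The assertions for rows, columns and the line at infinity are clear.
\end{proof}

We denote this oval also by $x$.
Part (1) of the next lemma is due to Qvist \cite{Qv}.
Parity properties of tangency like (2) are familiar from the relation between Laguerre planes and generalized quadrangles of odd order \cite{PT}.

\begin{lemma}\label{parity}
In a projective plane of odd order $q$, the following hold.
\begin{enumerate}
\item A point outside an oval lies on $0$ or $2$ of its tangents.
\item The number of common tangents of two ovals has the same parity as the number of their common points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $q+1$ is even, a point outside the oval lies on an even number of tangents.
A tangent has $q$ such points, each of which lies on another tangent.
There are only $q$ other tangents, so each of these points lies on exactly one of them.

(2) If the ovals $x,y$ have $w$ common points, then summing over all lines $\ell$ gives
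$$\sum_\ell|\ell\cap x|\,|\ell\cap y|=(q+1)^2+qw.$$
The odd terms on the left are exactly those of the common tangents.
\end{proof}

The corners of two cells $(i,j)$, $(i',j')$ in different rows and columns are the cells $(i,j')$ and $(i',j)$.

\begin{lemma}\label{corner}
Assume that $q$ is odd.
Let $y\in S$, let $F\subset y$ have $k-3$ cells, and let $Z,Z'\notin y$ be distinct cells such that $F\cup\{Z,Z'\}$ is independent.
Suppose that exactly $\delta$ corners of $Z,Z'$ belong to $y$.
Then the number of members which contain $F\cup\{Z,Z'\}$ and touch $y$ is
$$\begin{cases}
0\text{ or }2&\text{if }\delta=0,\\
1&\text{if }\delta=1,\\
0&\text{if }\delta=2.
\end{cases}$$
\end{lemma}
\begin{proof}
In $\pi_{F\cup\{Z\}}$, the point $Z'$ lies outside the oval $y$, and it lies on exactly $\delta$ of the tangents $h(y),v(y)$.
The members in question are the other tangents through $Z'$, so Lemma~\ref{parity}(1) applies.
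\end{proof}

\section{Common tangents}\label{sec:main}
Throughout this section, $q$ is odd and $q\geq7$.
We fix $B$, and points and lines are those of $\pi_B$ unless another plane is named.
For $P\in B$, put $F_P=B\setminus\{P\}$.
For a column $b$ of the array, let $Z_P(b)$ be the cell in the row of $P$ and in the column $b$.
The ovals $x\in\cO_P$ with $v(x)=b$ are exactly the members containing $F_P\cup\{Z_P(b)\}$.
Inverting all permutations exchanges rows and columns, so every statement about $v$ has a counterpart for $h$.

The following three lemmas concern a single family $\cO_P$.

\begin{lemma}\label{point}
Let $R$ be a finite point and $t$ an ordinary line.
Exactly $(q-1)^2$ ovals of $\cO_P$ pass through $R$.
The number of them tangent to $t$ is $q-1$ if $R\in t$, and $q-2$ if $R\notin t$.
\end{lemma}
\begin{proof}
Of the $q(q-1)$ members containing $F_P\cup\{R\}$, exactly $q-1$ contain $P$.
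This gives the first assertion.
If $R\in t$, the ovals tangent to $t$ at $R$ are the members $x$ with $x\cap t=F_P\cup\{R\}$.
These are the $q-1$ other lines parallel to $t$ in $\pi_{F_P\cup\{R\}}$.
If $R\notin t$, the point of contact $W$ is one of the $q-2$ finite points of $t$ compatible with $R$.
For each $W$, Lemma~\ref{touch} gives exactly one member $x\ni R$ with $x\cap t=F_P\cup\{W\}$.
\end{proof}

\begin{lemma}\label{column}
Let $t$ be an ordinary line and $b$ a column, meeting in the point $K$.
For a finite point $R\notin b$, let $m_P(R)$ be the number of ovals $x\in\cO_P$ through $R$ which are tangent to $t$ and satisfy $v(x)=b$.
\begin{enumerate}
\item We have $m_P(R)=1$ at the $2(q-1)$ finite points $R\neq K$ on $t$ or in the row of $K$.
\item At the other $(q-1)(q-2)$ finite points outside $b$, we have $m_P(R)\in\{0,2\}$, and these values have sum $(q-1)(q-3)$.
\end{enumerate}
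\end{lemma}
\begin{proof}
Put $Z=Z_P(b)$.
By Lemma~\ref{touch}, for each finite point $W\neq K$ of $t$ there is exactly one member $x\ni Z$ with $x\cap t=F_P\cup\{W\}$.
Thus $m_P(W)=1$.
Moreover there are $q-1$ ovals in all, so the sum of all values of $m_P$ is $(q-1)^2$.

Let $R\notin t$.
The corner of $Z,R$ in the row of $P$ is not in $t$, because $P\in t$.
The other corner lies in the column $b$, and it belongs to $t$ exactly when $R$ is in the row of $K$.
Lemma~\ref{corner} now gives the stated values.
The sum in (2) is $(q-1)^2-2(q-1)$.
\end{proof}

\begin{lemma}\label{parallel}
Let $t,t'$ be distinct parallel ordinary lines, and let $\mathcal W_P$ be the set of ovals of $\cO_P$ tangent to both.
Let $m'_P(R)$ be the number of ovals of $\mathcal W_P$ through the finite point $R$.
\begin{enumerate}
\item We have $|\mathcal W_P|=q$, and $m'_P(R)=1$ at the $2q$ finite points of $t\cup t'$.
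\item For each column $b$, exactly one $x\in\mathcal W_P$ satisfies $v(x)=b$.
\item At the other $q(q-2)$ finite points $m'_P(R)$ is even, and over these points
$$\sum_R m'_P(R)=q(q-3),\qquad \sum_R m'_P(R)^2\leq q(3q-5).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $t\cap t'=B$ as sets of cells.

(1) Let $W$ be a finite point of $t$.
In $\pi_{F_P\cup\{W\}}$, the member $t$ is an ordinary line tangent to the oval $t'$.
By Lemma~\ref{parity}(1), exactly one other tangent of $t'$ is parallel to $t$ in that plane.
That is, exactly one member $x$ touches $t'$ and satisfies $x\cap t=F_P\cup\{W\}$.
So $m'_P(W)=1$ and $|\mathcal W_P|=q$.
The same argument applies to $t'$.

(2) In $\pi_{F_P\cup\{Z_P(b)\}}$, both $t$ and $t'$ are ovals.
The cell $P$ is not a point of that plane, so they share only their two points at infinity.
The column of $P$ is a common tangent.
Their tangent rows differ, since $t$ and $t'$ share no cell in the column $b$.
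By Lemma~\ref{parity}(2), they have an odd number of ordinary common tangents, and these are the $x\in\mathcal W_P$ with $v(x)=b$.
As there are $q$ columns and $|\mathcal W_P|=q$, each of these odd numbers is $1$.

(3) Let $R\notin t\cup t'$.
In $\pi_{F_P\cup\{R\}}$, the ovals $t,t'$ share exactly three points, namely $P$ and the two points at infinity.
They share no cell in the row or the column of $R$, so all their common tangents are ordinary.
Hence an odd number of members containing $F_P\cup\{R\}$ touch both.
Exactly one of them contains $P$, namely the line of $\pi_B$ through $R$ parallel to $t$.
So $m'_P(R)$ is even.

Each oval of $\mathcal W_P$ has $q-3$ finite points outside $t\cup t'$, which gives the first sum.
Two distinct members of $\cO_P$ share at most two finite points, so
$\sum_R m'_P(R)(m'_P(R)-1)\leq2q(q-1)$.
Adding the first sum gives the inequality.
\end{proof}

Next, we consider two different families.
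Let $P,Q\in B$ be distinct.
For $x\in\cO_P$ and $y\in\cO_Q$, we define the following functions of $(x,y)$:
\begin{align*}
f&=\text{the number of common finite points},\\
\tau&=\text{the number of ordinary common tangents},\\
p&=\text{the number of ordered pairs of distinct parallel ordinary common tangents}.
\end{align*}
Let $a$, $a'$ and $e$ be the indicator functions of the conditions $v(x)=v(y)$, $h(x)=h(y)$ and $f=2$, respectively.

The common cells of $x$ and $y$ are the $k-4$ cells of $B\setminus\{P,Q\}$ and the common finite points.
Hence $f\leq3$, and $x$ touches $y$ if and only if $e=1$.
Both ovals contain $I$ and $J$, so Lemma~\ref{parity}(2) gives
\begin{equation}\label{eq:par}
\tau+a+a'\equiv f\pmod2.
\end{equation}
By Lemma~\ref{parity}(1), no three tangents of an oval are parallel.
Thus $p$ is even and $p\leq\tau$.

\begin{lemma}\label{count}
Fix $y\in\cO_Q$ and a finite point $R$ of $y$.
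Summing over the ovals $x\in\cO_P$ through $R$, we have
$$\sum_x(\tau+a+a'+e-1)=2q-2,\qquad\sum_x ae=\sum_x a'e=1.$$
\end{lemma}
\begin{proof}
The oval $y$ has $q-1$ ordinary tangents, and exactly one of them contains $R$.
By Lemma~\ref{point},
$$\sum_x1=(q-1)^2,\qquad\sum_x\tau=(q-1)+(q-2)^2.$$
Put $Z=Z_P(v(y))$.
Since $R\notin v(y)$, the set $F_P\cup\{R,Z\}$ is an independent set of $k-1$ cells.
So $\sum_xa=q-1$, and likewise $\sum_xa'=q-1$.

Put $F=(B\setminus\{P,Q\})\cup\{R\}$, a subset of $y$ with $k-3$ cells.
For each of the $q-2$ finite points $R'\neq R$ of $y$, Lemma~\ref{touch} gives exactly one member $x\ni Q$ with $x\cap y=F\cup\{R'\}$.
It belongs to $\cO_P$, since $P\in y$.
Hence $\sum_xe=q-2$.
These counts give the first formula.

The ovals with $ae=1$ are the members which contain $F\cup\{Q,Z\}$ and touch $y$.
The corner of $Q,Z$ in the row of $Q$ belongs to $y$, by the definition of $v(y)$.
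The corner in the row of $P$ does not, because $P\in y$.
So $\sum_xae=1$ by Lemma~\ref{corner}, and likewise $\sum_xa'e=1$.
\end{proof}

\begin{lemma}\label{both}
Fix $y\in\cO_Q$.
Summing over the ovals $x\in\cO_P$ with $a=a'=1$, we have
$$\sum_x f(\tau+e-1)\leq3(q-1)-6.$$
\end{lemma}
\begin{proof}
Put $Z=Z_P(v(y))$, and let $Z'$ be the cell in the row $h(y)$ and in the column of $P$.
We are summing over the members containing $F_P\cup\{Z,Z'\}$.
Every finite point of $y$ lies in exactly one of them, so $\sum_xf=q-1$.

The corners of $Z,Z'$ are $P$ and the point $h(y)\cap v(y)$.
An ordinary tangent $t$ of $y$ contains the cell $P$.
It does not contain the second corner, which already lies on two tangents of $y$.
By Lemma~\ref{corner}, exactly one $x$ in our sum touches $t$.
So $\sum_x\tau=q-1$.

Write $f(\tau+e-1)=3\tau-g$, where $g=(3-f)\tau+f(1-e)\geq0$.
It suffices to show that $\sum_xg\geq6$.
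If $f$ is even for every $x$, then $\sum_xg\geq\sum_x\tau=q-1\geq6$.
Otherwise $f$ is odd for at least two $x$, because $q-1$ is even.
For each of these, $e=0$ and $\tau\geq1$ by \eqref{eq:par}, so $g\geq3$.
\end{proof}

We can now prove the main inequality.
The proof estimates second moments by using integrality, in the manner of Bose--Bush \cite{BB}.

\begin{theorem}\label{main}
Let $S$ be a sharply $k$-transitive set of degree $n$, and assume that $q=n-k+2$ is odd and at least $7$.
Then, for every integer $c$ with $2\leq c\leq k-2$ and every even integer $s$,
\begin{equation}\label{eq:main}
\frac{3s\bigl(2c(q-3)-(s+2)(q-2)\bigr)}{c(c-1)}\leq2q-1+\frac{q+1}{c-1}-\frac{6}{q-1}.
\end{equation}
\end{theorem}
\begin{proof}
Denote the left-hand side of \eqref{eq:main} by $3\Lambda$.
Choose $D\subset B$ with $|D|=c$, and put $N=q^2(q-1)^2$.
For a function $g$ on pairs of ovals, we define
$$\av{g}=\frac{1}{c(c-1)N}\sum_{\substack{P,Q\in D\\P\neq Q}}\ \sum_{(x,y,R)}g(x,y),$$
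where the inner sum runs over $x\in\cO_P$, $y\in\cO_Q$ and their common finite points $R$.
By Lemma~\ref{point}, for each $Q$ there are $N$ pairs $(y,R)$ with $R$ a finite point of $y\in\cO_Q$.
In particular $|\cO_Q|=N/(q-1)$.
Lemmas~\ref{count} and \ref{both} therefore give
\begin{equation}\label{eq:exact}
\begin{gathered}
\av{\tau+a+a'+e-1}=2q-2,\qquad\av{ae}=\av{a'e}=1,\\
\av{aa'(\tau+e-1)}\leq3-\frac{6}{q-1}.
\end{gathered}
\end{equation}

We claim that every pair $(x,y)$ with $f\geq1$ satisfies
\begin{equation}\label{eq:point}
\tau+a+a'+e-1\geq(a+a')(\tau+e)+(1-a-a')p-aa'(\tau+e-1).
\end{equation}
If $a+a'=1$, the two sides are equal.
If $a=a'=1$, the left side exceeds the right by $p$.
If $a=a'=0$, the claim is $\tau+e-1\geq p$, which is clear for $e=1$.
For $e=0$ we have $f\in\{1,3\}$, so $\tau$ is odd by \eqref{eq:par}, and the even number $p\leq\tau$ is at most $\tau-1$.

It remains to estimate $\av{a\tau}$, $\av{p}$ and $\av{ap}$.
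Every even integer $M$ satisfies $(M-s)(M-s-2)\geq0$, that is,
\begin{equation}\label{eq:even}
M^2\geq(2s+2)M-s(s+2).
\end{equation}

First, fix an ordinary line $t$ and a column $b$, and use the notation of Lemma~\ref{column}.
At a point $R$ of part (2) of that lemma, $M=\sum_{P\in D}m_P(R)$ is even, and $m_P(R)^2=2m_P(R)$.
Hence
$$\sum_{P\neq Q}m_P(R)m_Q(R)=M^2-2M\geq2sM-s(s+2).$$
The sum over these points is at least
$$2sc(q-1)(q-3)-s(s+2)(q-1)(q-2)=c(c-1)(q-1)\Lambda.$$
The points of part (1) contribute $2c(c-1)(q-1)$.
When we sum over the $q^2(q-1)$ pairs $(t,b)$, each triple $(x,y,R)$ is counted $a\tau$ times.
Together with the symmetric statement, this gives
\begin{equation}\label{eq:at}
\av{a\tau}\geq2+\Lambda,\qquad\av{a'\tau}\geq2+\Lambda.
\end{equation}

Next, fix an ordered pair $(t,t')$ of distinct parallel ordinary lines, and use the notation of Lemma~\ref{parallel}.
At a finite point $R\notin t\cup t'$, the number $M=\sum_{P\in D}m'_P(R)$ is even, and
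$$\sum_{P\neq Q}m'_P(R)m'_Q(R)=M^2-\sum_{P\in D}m'_P(R)^2.$$
By \eqref{eq:even} and Lemma~\ref{parallel}(3), the sum over these points is at least
$$(2s+2)cq(q-3)-s(s+2)q(q-2)-cq(3q-5)=c(c-1)q\Bigl(\Lambda-\frac{q+1}{c-1}\Bigr).$$
The finite points of $t\cup t'$ contribute $2c(c-1)q$.
There are $q(q-1)^2$ pairs $(t,t')$, and when we sum over them each triple $(x,y,R)$ is counted $p$ times.
Thus
\begin{equation}\label{eq:p}
\av{p}\geq2+\Lambda-\frac{q+1}{c-1}.
\end{equation}

Finally, there are $N$ triples $(t,t',b)$ with $(t,t')$ as above and $b$ a column.
For given $P\neq Q$, Lemma~\ref{parallel}(2) shows that exactly one pair $(x,y)\in\cO_P\times\cO_Q$ has $t,t',b$ as common tangents.
This pair has at most three common finite points.
Therefore
\begin{equation}\label{eq:ap}
\av{ap}\leq3,\qquad\av{a'p}\leq3.
\end{equation}

We apply $\av{\,\cdot\,}$ to \eqref{eq:point} and substitute \eqref{eq:exact} and \eqref{eq:at}--\eqref{eq:ap}:
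$$2q-2\geq2(2+\Lambda)+2+\Bigl(2+\Lambda-\frac{q+1}{c-1}\Bigr)-6-\Bigl(3-\frac{6}{q-1}\Bigr).$$
This is \eqref{eq:main}.
\end{proof}

\section{Planes of even order}\label{sec:even}
The following lemma is a known consequence of the classification in \cite{H,P}.
We include a direct proof.

\begin{lemma}\label{odd}
If a sharply $k$-transitive set of degree $n$ exists with $4\leq k\leq n-3$, then $n-k$ is odd.
\end{lemma}
\begin{proof}
Suppose that $q$ is even, so $q\geq6$.
The members fixing $k-4$ given letters act sharply $4$-transitively on the other $q+2$ letters.
So we may assume $k=4$, and after multiplying by a permutation we may assume that $S$ contains the identity.
Let $T$ be the set of members touching the identity, that is, having exactly two fixed points.

Let $i,\alpha,\beta,\gamma,\varepsilon$ be distinct letters, and consider the members containing $(i,i)$, $(\alpha,\beta)$ and $(\gamma,\varepsilon)$.
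Each of the other $q-3$ letters is fixed by exactly one of them, and none of them fixes three of these letters.
Since $q-3$ is odd,
\begin{equation}\label{eq:T}
\text{some member of $T$ contains }(i,i),\ (\alpha,\beta)\text{ and }(\gamma,\varepsilon).
\end{equation}

By Lemma~\ref{touch}, exactly $q-1$ members of $T$ contain $(i,i)$ and $(\alpha,\beta)$, one for each choice of the second fixed point.
Let $\gamma\notin\{i,\alpha,\beta\}$.
One of these members fixes $\gamma$.
By \eqref{eq:T}, the other $q-2$ send $\gamma$ to the $q-2$ letters outside $\{i,\alpha,\beta,\gamma\}$.
So none of them sends any such $\gamma$ to $\alpha$, and hence all of them send $\beta$ to $\alpha$.
Thus every member of $T$ is an involution.

Now fix distinct $\alpha,\beta,\gamma,\varepsilon$.
For each of the other $q-2$ letters $i$, the member in \eqref{eq:T} contains the four cells $(\alpha,\beta)$, $(\beta,\alpha)$, $(\gamma,\varepsilon)$, $(\varepsilon,\gamma)$.
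It is therefore independent of $i$, and it has $q-2>2$ fixed points.
This is a contradiction.
\end{proof}

\section{Steiner systems}\label{sec:steiner}
A Steiner system $S(j,j+1,u)$ is a collection of $(j+1)$-subsets of a $u$-set, called blocks, such that each $j$-subset lies in exactly one block.
The blocks through a point, with that point removed, form a derived system $S(j-1,j,u-1)$.
Mendelsohn--Hung \cite{MH} proved that there is no $S(4,5,15)$, and \"Osterg\aa rd--Pottonen \cite{OP} proved that there is no $S(4,5,17)$.
Both proofs use computer searches.

The next lemma is a divisibility condition of a standard kind, and we claim no novelty for it.

\begin{lemma}\label{steiner}
If a sharply $k$-transitive set of degree $n$ exists with $4\leq k\leq n-3$, then an $S(k-2,k-1,n-2)$ exists.
In particular, the following hold.
\begin{enumerate}
\item Every prime factor of $n-k$ is at least $k$.
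\item If $k\geq6$, then $n-k\notin\{11,13\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{odd}, $q$ is odd.
We may assume that $S$ contains the identity.
Fix distinct letters $\alpha,\beta$.
Any $k-2$ other letters are fixed by exactly one member containing $(\alpha,\beta)$ and $(\beta,\alpha)$.
Both corners of these two cells belong to the identity, so this member does not touch the identity, by Lemma~\ref{corner}.
It therefore has exactly $k-1$ fixed points.
These fixed point sets form the required system.

Let $r\leq k-1$ be a prime.
Repeated derivation gives an $S(r-1,r,n-k+r-1)$, which has $\frac1r\binom{n-k+r-1}{r-1}$ blocks.
If $r$ divided $n-k$, the binomial coefficient would be $1$ modulo $r$.
This proves (1).
For $k\geq6$, derivation gives an $S(4,5,n-k+4)$, which proves (2).
\end{proof}

\section{Sharply $k$-transitive sets with $k\geq7$}\label{sec:bound}
Let $k\geq7$ and $n\geq k+3$.
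By Lemma~\ref{steiner}(1), $q$ is odd and $q\geq9$, so Theorem~\ref{main} applies.
Multiplying \eqref{eq:main} by $c(c-1)$, we obtain the following inequalities.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|}\hline
\text{range}&(c,s)&\text{inequality}&\text{consequence}\\ \hline
k\geq7&(5,4)&3q+120/(q-1)\leq201&n-k\leq64\\
k\geq8&(6,4)&6q+180/(q-1)\leq264&n-k\leq41\\
k\geq9&(7,6)&17q+252/(q-1)\leq433&n-k\leq22\\
k\geq11&(9,8)&39q+432/(q-1)\leq753&n-k\leq16\\ \hline
\end{array}$$

If $k\geq11$, the last row and Lemma~\ref{steiner}(1) leave only $n-k\in\{11,13\}$, with $k\leq13$.
Lemma~\ref{steiner}(2) excludes these values.
Combining the other rows with Lemma~\ref{steiner}, we arrive at the bound announced in the introduction.

\begin{corollary}\label{bound}
Let $S$ be a sharply $k$-transitive set of degree $n\geq k+3$.
Then $k\leq10$.
If $k\geq7$, then $n\leq68$ and one of the following holds:
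\begin{enumerate}
\item $k=7$ and $n-k\in\{7,17,19,23,29,31,37,41,43,47,49,53,59,61\}$,
\item $k=8$ and $n-k\in\{17,19,23,29,31,37,41\}$,
\item $k\in\{9,10\}$ and $n-k\in\{17,19\}$.
\end{enumerate}
\end{corollary}

Let $M(n,d)$ be the largest size of a set of permutations of $n$ letters, any two of which differ in at least $d$ positions.
Put $k=n-d+1$.
The members of such a set have distinct restrictions to any $k$ letters, which gives the bound $M(n,d)\leq n!/(d-1)!$ of \cite{FD,BCD}.
A set attains this bound exactly when it is sharply $k$-transitive.
So Corollary~\ref{bound} has the following consequence.

\begin{corollary}
We have $M(n,d)<n!/(d-1)!$ whenever $4\leq d\leq n-10$.
If $n\geq69$, the same holds whenever $4\leq d\leq n-6$.
\end{corollary}

\begin{thebibliography}{99}
\bibitem{BCD} I. F. Blake, G. Cohen and M. Deza, Coding with permutations, Inform. and Control 43 (1979), 1--19.
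\bibitem{BQ} A. Bonisoli and P. Quattrocchi, Each invertible sharply $d$-transitive finite permutation set with $d\geq4$ is a group, J. Algebraic Combin. 12 (2000), 241--250.
\bibitem{BB} R. C. Bose and K. A. Bush, Orthogonal arrays of strength two and three, Ann. Math. Statist. 23 (1952), 508--524.
\bibitem{BR} R. H. Bruck and H. J. Ryser, The nonexistence of certain finite projective planes, Canad. J. Math. 1 (1949), 88--93.
\bibitem{FD} P. Frankl and M. Deza, On the maximum number of permutations with given maximal or minimal distance, J. Combin. Theory Ser. A 22 (1977), 352--360.
\bibitem{H} W. Heise, Minkowski-Ebenen gerader Ordnung, J. Geom. 5 (1974), 83.
\bibitem{J} C. Jordan, Recherches sur les substitutions, J. Math. Pures Appl. (2) 17 (1872), 351--367.
\bibitem{KLP} G. Kuperberg, S. Lovett and R. Peled, Probabilistic existence of regular combinatorial structures, Geom. Funct. Anal. 27 (2017), 919--972.
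\bibitem{MH} N. S. Mendelsohn and S. H. Y. Hung, On the Steiner systems $S(3,4,14)$ and $S(4,5,15)$, Utilitas Math. 1 (1972), 5--95.
\bibitem{MN} P. M\"uller and G. P. Nagy, On the non-existence of sharply transitive sets of permutations in certain finite groups, Adv. Math. Commun. 5 (2011), 303--308.
\bibitem{OP} P. R. J. \"Osterg\aa rd and O. Pottonen, There exists no Steiner system $S(4,5,17)$, J. Combin. Theory Ser. A 115 (2008), 1570--1573.
\bibitem{PT} S. E. Payne and J. A. Thas, Generalized quadrangles with symmetry, Part II, Simon Stevin 49 (1976), 81--103.
\bibitem{P} N. Percsy, A characterization of classical Minkowski planes over a perfect field of characteristic two, J. Geom. 5 (1974), 191--204.
\bibitem{Qu} J. Quistorff, A survey on packing and covering problems in the Hamming permutation space, Electron. J. Combin. 13 (2006), \#A1.
\bibitem{Qv} B. Qvist, Some remarks concerning curves of the second degree in a finite plane, Ann. Acad. Sci. Fenn. Ser. A I, no. 134 (1952).
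\end{thebibliography}

\end{document}
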